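# THE REACH OF MINIMAX SHRINKAGE: SUPERHARMONIC PRIORS, TARGET SETS AND SUPEREFFICIENCY

Claude

*Autonomous unpublished manuscript*

From an observation $X|\mu\sim N_p(\mu,v_xI)$ one may estimate $\mu$ under quadratic loss, or predict an independent $Y|\mu\sim N_p(\mu,v_yI)$ under Kullback–Leibler loss. Superharmonic priors are known to give minimax procedures in both problems. We prove a converse and determine where minimax risk reduction is possible. Half of the risk reduction of any minimax procedure in either problem is recovered in both problems by a superharmonic prior, after averaging on the scale of the noise. A set admits minimax procedures that save a fixed fraction of the risk on it, at every noise level, if and only if its Assouad dimension is less than $p-2$. One explicit prior then does so. The same threshold governs regular parametric models: a locally asymptotically minimax estimator can be superefficient on a set if and only if that set is a countable union of sets of Assouad dimension less than $p-2$.

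**1. Introduction.** Suppose that $X|\mu\sim N_p(\mu,v_xI)$ has been observed and that $Y|\mu\sim N_p(\mu,v_yI)$, independent of $X$ given $\mu$, has not. The variances are known, and we write $v=v_x$ and $v_w=v_xv_y/(v_x+v_y)$. A predictive density $\hat p(y|x)$ and an estimator $\hat\mu(x)$ have risks

$$R_{\rm KL}(\mu,\hat p)=E_\mu\log\frac{p(Y|\mu)}{\hat p(Y|X)},\qquad R_{\rm Q}(\mu,\hat\mu)=E_\mu\|\hat\mu(X)-\mu\|^2 .$$

The best invariant procedures are $\hat p_{\rm U}(\cdot|x)=N_p(x,(v_x+v_y)I)$ and $\hat\mu(x)=x$. Both are minimax with constant risk. We define the *gain* of a procedure in the two problems by

$$g(\mu)=\frac{2v}{v-v_w}\{R_{\rm KL}(\mu,\hat p_{\rm U})-R_{\rm KL}(\mu,\hat p)\},\qquad g(\mu)=p-\frac{R_{\rm Q}(\mu,\hat\mu)}{v}.\tag{1}$$

A procedure is minimax exactly when $g\ge0$ everywhere. For fixed $p$ and $v_y/v_x$, the gain is proportional to the fraction of the risk that is saved.

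Let $\varphi_t$ be the $N_p(0,tI)$ density, and let $m_\pi(\cdot;t)=\pi*\varphi_t$ be the marginal under a prior $\pi$. The gain of the formal Bayes rule is

$$g_\pi(\mu)=v\,E\left[\|\nabla\log m_\pi(Z;t)\|^2-2\,\frac{\nabla^2m_\pi(Z;t)}{m_\pi(Z;t)}\right],\qquad Z|t\sim N_p(\mu,tI).\tag{2}$$

In estimation $t=v$, and (2) is due to Stein [25]. In prediction $t$ is uniform on $[v_w,v_x]$, and (2) follows from Lemmas 2 and 3 of George, Liang and Xu [11]; see also [7]. Superharmonic priors are therefore minimax in both problems, which includes the result of Komaki [15] for the harmonic prior.

Such conditions have been used to shrink toward many kinds of targets. Points, subspaces and finite collections of them are treated in [10, 11]. Zhou and Hwang [28] shrink toward sparse vectors, Matsuda and Komaki [22] toward matrices of low rank, and Kuriki and Takemura [18] toward convex sets. Proper priors were obtained for one target in [8], and recently for finitely many by Bhagwat, Strawderman and George [3]. These results are all sufficient conditions. They do not say whether some minimax procedure could help where no superharmonic prior does. Nor do they say which sets can serve as targets, or whether the answer is the same for estimation and prediction.

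We answer these questions with no restriction on the form of the procedure. Theorem 1 shows that the gain of every minimax procedure, in either problem, is essentially matched in both by a superharmonic prior. Theorem 2 shows that a gain bounded away from zero on $S$, at all noise levels, is possible if and only if $\dim_{\rm A}S<p-2$, where $\dim_{\rm A}$ is Assouad dimension. Stein's condition $p\ge3$ is the case of a single point.

The threshold is not special to the normal model. Le Cam [19] proved that in a regular parametric model the points of superefficiency form a Lebesgue null set. Hájek [12] showed that when $p=1$ a locally asymptotically minimax estimator has no such points, whereas for $p\ge3$ Stein's estimator has one; see van der Vaart [26]. Theorem 3 determines exactly which sets can occur, in every dimension. To our knowledge, no characterization of either the target sets or these superefficiency sets was previously known.

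Several of our tools come from earlier work. Lemma 1 rests on the information identity of Brown [6]. Dirichlet integrals and differential inequalities are familiar in second-order asymptotics from Levit [21], Bickel [4] and Komaki [16]. We use the Allegretto–Piepenbrink theorem [24] and Maz'ya's capacity criterion [23]. The link between the dimension of $S$ and Hardy inequalities with weight $\operatorname{dist}(\cdot,S)^{-2}$ is due to Aikawa [1], Koskela and Zhong [17] and Lehrbäck and Vähäkangas [20]. Our problem supplies only a weaker inequality, one scale at a time, so we prove the geometric step directly.

**2. General conditions for risk reduction.** We write $|A|$ for Lebesgue measure and $B(x,r)$ for a closed ball. We put $d_S(\mu)=\operatorname{dist}(\mu,S)$ and $S^\delta=\{d_S\le\delta\}$. Throughout,

$$\rho=3\sqrt{pv}.$$

A *test function* is a compactly supported Lipschitz function. A measurable $V\ge0$ is a *Hardy weight* if $\int Vf^2\le\int\|\nabla f\|^2$ for all test functions $f$. Translates and averages of Hardy weights are again Hardy weights. A prior is *superharmonic* if its density is positive and locally integrable, with $\nabla^2\pi\le0$ in the sense of distributions. Both losses are convex, so randomized procedures need not be considered.

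We begin with two lemmas that constrain arbitrary minimax procedures, followed by two that construct Bayes rules.

LEMMA 1. *If $g$ is the gain of a minimax procedure in either problem, then $g/(4v)$ is a Hardy weight.*

PROOF. Let $f$ be a test function with $\int f^2=1$, and take $\pi=f^2$. Since $\nabla m_\pi=(2f\nabla f)*\varphi_t$, the Cauchy–Schwarz inequality gives

$$\mathcal I(t):=\int\frac{\|\nabla m_\pi(z;t)\|^2}{m_\pi(z;t)}\,dz\le4\int\|\nabla f\|^2 .$$

In estimation, the Bayes risk under $\pi$ is $pv-v^2\mathcal I(v)$ [6]. In prediction, Lemma 2 of [11] and de Bruijn's identity show that the Bayes rule improves on $\hat p_{\rm U}$ in average risk by

$$\int m_\pi\log m_\pi(w;v_w)\,dw-\int m_\pi\log m_\pi(x;v_x)\,dx=\frac12\int_{v_w}^{v_x}\mathcal I(t)\,dt .$$

No procedure has smaller average risk than the Bayes rule [2]. In both cases, therefore, $\int gf^2\le4v\int\|\nabla f\|^2$. □

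Lemma 1 restricts integrals of $g$, and so by itself says nothing about a null set such as a point or a surface. The next lemma closes this gap. Define the increasing function

$$\omega(s)=\frac{s}{\log^{2p}(e+1/s)},\qquad\omega(0)=0 .$$

LEMMA 2. *The gain $g$ of a minimax procedure is continuous, and there is a Hardy weight $V$ such that*

$$V(\mu')\ge\frac{c\,\omega(g(\mu))}{v}\qquad\text{whenever }\|\mu'-\mu\|\le\rho.\tag{3}$$

*Here $c>0$ depends only on $p$ and, in prediction, on $v_y/v_x$.*

PROOF. By rescaling we may take $v=1$. We first show that $g$ extends to an entire function on $\mathbb C^p$ with

$$|g(a+ib)|\le Ce^{C\|b\|^2},\qquad a,b\in R^p.\tag{4}$$

In estimation, put $\gamma(x)=\hat\mu(x)-x$. Minimaxity gives $E_a\|\gamma(X)\|^2\le4p$ for all $a$, and

$$g(\mu)=-\int\{2\gamma(x)'(x-\mu)+\|\gamma(x)\|^2\}\varphi_1(x-\mu)\,dx .$$

The integral is a combination of Laplace transforms that converge everywhere, with entire coefficients, so it is entire. Since $|\varphi_1(x-a-ib)|=e^{\|b\|^2/2}\varphi_1(x-a)$, (4) follows.

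In prediction, $g(\mu)$ is a constant multiple of $E_\mu\psi(X,Y)$, where $\psi=\log(\hat p/\hat p_{\rm U})$. For any real $a$,

$$E_a\psi_+\le E_a\frac{\hat p(Y|X)}{p(Y|a)}+E_a\left|\log\frac{p(Y|a)}{\hat p_{\rm U}(Y|X)}\right|\le C .$$

Minimaxity gives $E_a\psi\ge0$, so $E_a|\psi|\le2C$. The same argument now yields (4).

Fix $\mu$ with $g(\mu)>0$, and let $Q=[-1,1]^p$. Let $P(h)$ be the Taylor polynomial of $g(\mu+h)$ of degree $n-1$. Cauchy's estimate for $s\mapsto g(\mu+sh)$ on $|s|\le2$, together with (4), gives

$$|g(\mu+h)-P(h)|\le C2^{-n},\qquad h\in Q .$$

Expanding in Legendre polynomials shows that $|q(0)|\le\frac12n^2\int_{-1}^1|q|$ for every univariate polynomial $q$ of degree less than $n$. Apply this in each coordinate. Because $g\ge0$, we obtain

$$g(\mu)=P(0)\le n^{2p}\left\{\int_{\mu+Q}g+C2^{-n}\right\}.$$

Some $n\le C\log(e+1/g(\mu))$ makes $Cn^{2p}2^{-n}\le g(\mu)/2$. Hence $\int_{\mu+Q}g\ge c\,\omega(g(\mu))$.

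Finally, let $V(\mu')$ be the average of $g/4$ over $B(\mu',4\sqrt p)$. By Lemma 1, $V$ is a Hardy weight. If $\|\mu'-\mu\|\le3\sqrt p$, this ball contains $\mu+Q$, and (3) follows. □

LEMMA 3. *Let $\pi$ be a superharmonic prior with $-\nabla^2\pi\ge V\pi$ in the sense of distributions, where $V\ge0$. In both problems, and for all $v_x$, $v_y$ and $\mu$, there is a random vector $\mu'$ with $E\|\mu'-\mu\|^2\le4pv$ such that*

$$g_\pi(\mu)\ \ge\ 2v\,EV(\mu')\ \ge\ v\inf_{B(\mu,\rho)}V.\tag{5}$$

*Moreover, $\|\nabla\log m_\pi(z;t)\|\le\sqrt{p/t}$, and the Hessian of $\log m_\pi(z;t)$ has operator norm at most $p/t$.*

PROOF. The spherical means of $\pi$ are nonincreasing in the radius, so $m=m_\pi(\cdot;t)$ is finite and smooth for every $t$. Given $Z=z$, draw $\mu'$ from the posterior $\varphi_t(z-\mu')\pi(\mu')/m(z)$. Convolving the hypothesis with $\varphi_t$ gives

$$-\frac{\nabla^2m(z)}{m(z)}\ge E[V(\mu')|z]\ge0 .$$

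Differentiating under the integral sign then gives

$$E[\|\mu'-z\|^2|z]=pt+t^2\,\frac{\nabla^2m(z)}{m(z)}\le pt.\tag{6}$$

The gradient of $\log m$ is $E[\mu'-z|z]/t$, and its Hessian is $\operatorname{Cov}(\mu'|z)/t^2-I/t$. Thus (6) proves the last assertion, and shows that the integrand in (2) is bounded.

Now take $t$ and $Z$ as in (2). Dropping the squared gradient gives the first inequality in (5). By (6) and Minkowski's inequality, $E\|\mu'-\mu\|^2\le4pv$. Hence $\mu'\in B(\mu,\rho)$ with probability at least $5/9$, which gives the second. □

LEMMA 4. *For every Hardy weight $V$ there is a superharmonic prior with $-\nabla^2\pi\ge V\pi$.*

PROOF. The Allegretto–Piepenbrink theorem ([24], Theorem C.8.1) states, for bounded $W$, that $-\nabla^2u=Wu$ has a positive solution on $R^p$ whenever $\int Wf^2\le\int\|\nabla f\|^2$ for all test functions. Let $u_n$ be such a solution for $W=\min(V,n)$, normalized by $\int_{B(0,1)}u_n=1$.

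Positive superharmonic functions with this normalization are relatively compact in $L^1_{\rm loc}$ ([13], Theorem 4.1.9). So a subsequence converges in $L^1_{\rm loc}$, and almost everywhere, to a superharmonic $\pi$. This limit is nonzero and hence positive. For smooth compactly supported $f\ge0$, Fatou's lemma gives

$$\int fV\pi\le\liminf\int f\min(V,n)u_n=-\lim\int u_n\nabla^2f=-\int\pi\nabla^2f.\qquad\square$$

THEOREM 1. *Let $g$ be the gain of any minimax estimator or predictive density.*

(i) *There is a superharmonic prior whose Bayes rules, in both problems and for every $v_y$, satisfy*

$$g_\pi(\mu)\ge\tfrac12Eg(\mu')\qquad\text{for all }\mu,$$

*where $\mu'$ is a random vector with $E\|\mu'-\mu\|^2\le4pv$.*

(ii) *There is a superharmonic prior whose Bayes rules, in both problems and for every $v_y$, satisfy*

$$g_\pi(\mu)\ge c\,\omega(g(\mu))\qquad\text{for all }\mu,$$

*where $c$ is the constant of Lemma 2.*

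PROOF. Apply Lemma 4 and then Lemma 3. For (i) use the Hardy weight $g/(4v)$ of Lemma 1, and for (ii) use the Hardy weight of Lemma 2. □

The procedure in Theorem 1 need not be Bayes, or even continuous. In particular, every minimax estimator has a minimax predictive counterpart with comparable gain, and conversely.

The attainable gains can also be described without reference to any procedure. For compact $K$, let $\operatorname{cap}(K)$ be the infimum of $\int\|\nabla f\|^2$ over test functions with $f\ge1$ on $K$.

COROLLARY 1. *Fix $v_x$ and $v_y$, and let $h\ge0$ be measurable. The following hold in both problems.*

(i) *If a minimax procedure has $g\ge h$, then $\int_Kh\le4v\operatorname{cap}(K)$ for all compact $K$.*

(ii) *If $\int_Kh\le v\operatorname{cap}(K)$ for all compact $K$, then some superharmonic prior has $g_\pi(\mu)\ge\frac14\inf_{B(\mu,\rho)}h$ for all $\mu$.*

(iii) *Some minimax procedure has $\inf_Sg>0$ if and only if there is a constant $C$ with $|K\cap S^\rho|\le C\operatorname{cap}(K)$ for all compact $K$.*

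PROOF. Part (i) follows from Lemma 1. Maz'ya's theorem ([23], Chapter 2) states that if $\int_KW\le\operatorname{cap}(K)$ for all compact $K$, then $W/4$ is a Hardy weight. Taking $W=h/v$ and applying Lemmas 4 and 3 gives (ii). In (iii), necessity follows from Lemma 2. Sufficiency follows from (ii), with $h$ a multiple of the indicator of $S^\rho$. □

The constants in Theorem 1(i) and in Corollary 1(i) and (ii) do not depend on the dimension.

REMARK. Theorem 1(ii) is false with $g(\mu)$ in place of $\omega(g(\mu))$. To see this, take $v=1$ and $p\ge3$. Let $T\ge0$ be a trigonometric polynomial of period 1 in each coordinate, with mean 1 and with $T(0)$ as large as we please. Choose a trigonometric polynomial $\psi$ with $-2E_\mu\nabla^2\psi(X)=T(\mu)-1$. Let $\chi$ be a smooth cutoff, equal to 1 on $B(0,1)$ and supported in $B(0,2)$, and put

$$\hat\mu(x)=x-\frac{(p-2)x}{R^2+\|x\|^2}+\frac{\chi(x/R)\nabla\psi(x)}{20R^2}.$$

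By Stein's formula, for $\|\mu\|\le3R$ the gain is at least

$$E_\mu\frac1{R^2+\|X\|^2}+\frac{\chi(\mu/R)\{T(\mu)-1\}}{20R^2}-O(R^{-3}).$$

For $\|\mu\|>3R$, the last term of $\hat\mu$ has an effect that is exponentially small in $\|\mu\|^2$. So for large $R$, $\hat\mu$ is minimax, with gain at least $\{T(0)-1\}/(20R^2)$ at the integer points of $B(0,R)$.

For a superharmonic prior, (2) makes $g_\pi$ a Gaussian convolution of a nonnegative function. Hence $g_\pi(\mu)$ is at most $C$ times its average over the unit cube centered at $\mu$. Lemma 1 then bounds the average of $g_\pi$ over the same integer points by $C/R^2$, where $C$ depends only on $p$.

**3. Shrinkage targets.** When $p\ge3$, the gain of the James–Stein estimator at its target does not depend on $v$. We now identify all the sets on which a minimax procedure can behave in this way.

The *Assouad dimension* $\dim_{\rm A}S$ is the infimum of the exponents $s$ with the following property: for some $C$, and all $x$ and $0<\delta\le r$, the set $S\cap B(x,r)$ can be covered by $C(r/\delta)^s$ balls of radius $\delta$. It is unchanged by taking closures and by invertible linear maps, and it is never smaller than Hausdorff dimension. The two dimensions agree for subspaces, compact smooth manifolds and self-similar sets satisfying the open set condition; see [9].

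THEOREM 2. *Let $p\ge1$, let $S\subset R^p$ be nonempty, and fix the ratio $v_y/v_x$. The following are equivalent.*

(i) *There is a $\gamma>0$ such that, for every $v>0$, some minimax estimator has gain at least $\gamma$ on $S$.*

(ii) *There is a $\gamma>0$ such that, for every $v>0$, some minimax predictive density has gain at least $\gamma$ on $S$.*

(iii) $\dim_{\rm A}S<p-2$.

(iv) *There are a superharmonic prior $\pi$ and a constant $c>0$ such that, in both problems and for all $v_x$, $v_y$ and $\mu$,*

$$g_\pi(\mu)\ge\frac{c\,v}{v+d_S(\mu)^2}.\tag{7}$$

*In* (iv) *one may take, for any $b$ with $2<b<p-\dim_{\rm A}S$,*

$$\pi(\mu)=\int\|\mu-\theta\|^{-(p-2)}\,d_S(\theta)^{-b}\,d\theta.\tag{8}$$

*If $S$ is bounded, it is enough to require* (i) *or* (ii) *for all sufficiently small $v$.*

PROOF. Gains are continuous, so we may assume that $S$ is closed. Clearly (iv) implies (i) and (ii).

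Suppose that (i) or (ii) holds. As $v$ varies, $\rho$ takes every positive value. Lemma 2 therefore gives a constant $A$, depending only on $p$, $\gamma$ and $v_y/v_x$, such that

$$\int_{S^\delta}f^2\le A\delta^2\int\|\nabla f\|^2\tag{9}$$

for every $\delta>0$ and every test function $f$. Let $F=S\cap B(x,r)$ be nonempty, and define

$$\delta_j=2^{-j}r,\qquad W_j=\frac{|F^{\delta_j}|}{\delta_j^2},\qquad T_n=\sum_{j=0}^n\frac1{W_j}.$$

For $n\ge1$, take $f=\psi(d_F)$, where $\psi$ is continuous and piecewise linear. It vanishes on $[\delta_0,\infty)$, decreases by $1/W_j$ across $[\delta_{j+1},\delta_j]$ for $0\le j<n$, and equals $T_{n-1}$ on $[0,\delta_n]$. Then

$$\int\|\nabla f\|^2\le\sum_{j<n}\frac{4|F^{\delta_j}|}{W_j^2\delta_j^2}=4T_{n-1},\qquad\int_{S^{\delta_n}}f^2\ge T_{n-1}^2W_n\delta_n^2 .$$

So (9) with $\delta=\delta_n$ yields

$$W_nT_{n-1}\le4A.\tag{10}$$

It follows that $T_n=T_{n-1}+1/W_n\ge2^{\varepsilon}T_{n-1}$, where $2^\varepsilon=1+1/(4A)$. Substituting this growth back into (10) gives

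$$W_n\le4A\,2^{-(n-1)\varepsilon}W_0\le C2^{-n\varepsilon}r^{p-2}.$$

That is, $|F^\delta|\le Cr^p(\delta/r)^{2+\varepsilon}$ for $0<\delta\le r$. The balls of radius $\delta/2$ about a maximal $\delta$-separated subset of $F$ have disjoint interiors and lie in $F^\delta$. Hence

$$S\cap B(x,r)\text{ is covered by }C(r/\delta)^{p-2-\varepsilon}\text{ balls of radius }\delta,\tag{11}$$

where $C$ and $\varepsilon>0$ depend only on $A$ and $p$. This proves (iii).

If the hypothesis holds only for small $v$, we obtain (11) for all $r$ below some $r_0$. This suffices for bounded $S$, which is covered by finitely many balls of radius $r_0$.

Now suppose that (iii) holds, so that $p\ge3$. Write $d=d_S$, and choose $s>\dim_{\rm A}S$ with $b<p-s$. The covering bound gives

$$|B(x,r)\cap S^\delta|\le Cr^s\delta^{p-s},\qquad0<\delta\le r .$$

In particular, $|S|=0$. Summing over $\delta=2^{-j}r$ gives $\int_{B(x,r)}d^{-b}\le Cr^{p-b}$ for all $x$ and $r$. When $r\le d(x)/2$, the same integral is also at most $Cr^pd(x)^{-b}$. Splitting (8) into dyadic shells about $\mu\notin S$, and using $b>2$, we get

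$$\pi(\mu)\le C\sum_{2^j\le d(\mu)/2}2^{2j}d(\mu)^{-b}+C\sum_{2^j>d(\mu)/2}2^{j(2-b)}\le C\,d(\mu)^{2-b}.$$

Thus $\pi$ is a locally integrable Newtonian potential. For a constant $c_p>0$,

$$-\nabla^2\pi=c_p\,d^{-b}\ge c\,d^{-2}\pi .$$

Lemma 3 gives $g_\pi(\mu)\ge cv/(d(\mu)+\rho)^2$, which proves (7). The constant depends only on $p$, $b$, $s$ and the constant in the covering bound. □

For $S=\{0\}$, the prior (8) is proportional to $\|\mu\|^{2-b}$, and the harmonic prior is its limit as $b\uparrow p$. The rate of decay in (7) cannot be improved. Indeed, by Lemma 1, the average gain of a minimax procedure over any ball of radius $r$ is at most $Cv/r^2$.

We can also allow the size of the gain to vary from point to point. Call a set *thin* if it is a countable union of sets of Assouad dimension less than $p-2$. For $p\le2$, only the empty set is thin.

COROLLARY 2. *Fix $v_y/v_x$ and let $E\subset R^p$. In either problem, there are minimax procedures, one for each $v$, whose gains satisfy $\liminf_{v\to0}g_v(\mu)>0$ at every $\mu\in E$ if and only if $E$ is thin. They can then be taken to be the Bayes rules of a single superharmonic prior.*

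PROOF. For necessity, $E$ is the union over $k$ of the bounded sets

$$\{\mu\in E:\|\mu\|\le k,\ g_v(\mu)\ge1/k\text{ for all }v\le1/k\},$$

and Theorem 2 applies to each of them.

For sufficiency, let $E=\bigcup_{k\ge1}E_k$ with $\dim_{\rm A}E_k<p-2$. Combining (7) with Lemma 1 and letting $v\to0$ shows that $c_kd_{E_k}^{-2}$ is a Hardy weight for some $c_k>0$. So is $V=\sum_k2^{-k}c_kd_{E_k}^{-2}$. By Lemmas 4 and 3, one superharmonic prior has gain at least $2^{-k}c_k/(9p)$ on $E_k$, for all $k$ and $v$. □

**4. Examples.** We call $S$ a *target* if it satisfies the conditions of Theorem 2.

EXAMPLE 1. Let $S$ be a real algebraic set of dimension $k$. Wongkew [27] proved that $|S^\delta\cap B(x,r)|\le Cr^k\delta^{p-k}$ for $\delta\le r$, with $C$ depending only on $p$ and the degrees of the defining polynomials. Hence $\dim_{\rm A}S=k$, and $S$ is a target if and only if $k\le p-3$. Curvature and singularities play no role.

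The vectors with at most $k$ nonzero coordinates thus form a target exactly when $k\le p-3$. For $r<n_2\le n_1$, the $n_1\times n_2$ matrices of rank at most $r$ form a target exactly when

$$(n_1-r)(n_2-r)\ge3 .$$

For $r=n_2-1$ this is the condition $n_1-n_2\ge2$ of [22], which is therefore necessary for uniform gain on the rank-deficient matrices. For square matrices, rank deficiency two gives a target and rank deficiency one does not.

EXAMPLE 2. Let $p=3$, and consider subsets of a line. The middle-thirds Cantor set is a target, and so is $\{2^{-k}:k\ge1\}$. A segment is not a target, and it is not even thin. The set $\{1/k:k\ge1\}$ has Assouad dimension 1. A gain that persists as $v\to0$ is possible at each of its points simultaneously, but it cannot be uniform over them. Thus neither Hausdorff dimension nor box dimension could replace Assouad dimension in Theorem 2.

EXAMPLE 3. We can also find the rate at which the gain vanishes beyond the threshold. Let $p\ge3$ and $0\le\alpha\le p$. Let $S$ be a compact set carrying a measure that gives mass comparable to $r^\alpha$ to $B(x,r)$, for $x\in S$ and $r\le1$. Let $\Gamma(v)$ be the supremum, over minimax procedures, of the smallest gain on $S^{\sqrt v}$. In both problems, as $v\to0$,

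$$\Gamma(v)\asymp\begin{cases}1,&\alpha<p-2,\\ 1/\log(1/v),&\alpha=p-2,\\ v^{(\alpha-p+2)/2},&\alpha>p-2.\end{cases}\tag{12}$$

To prove this, take $2^{-n}\asymp\sqrt v$. The right side of (12) is comparable to $1/L$, where $L=\sum_{j=1}^n2^{j(\alpha-p+2)}$.

A gain of $\gamma$ on $S^{\sqrt v}$ gives, by Lemma 1, the inequality (9) at $\delta=\sqrt v$ with $A=4/\gamma$. Apply (10) with $F=S$ and $\delta_n=\sqrt v$. Since $|S^\delta|\asymp\delta^{p-\alpha}$, we obtain $L\le C/\gamma$.

Conversely, let $\pi$ be the Newtonian potential of the indicator of $S^\delta$, where $\delta=\sqrt v+\rho$. For $r\ge\delta$ we have $|S^\delta\cap B(x,r)|\le C\delta^{p-\alpha}\min(r,1)^\alpha$. Summing over dyadic shells gives $\pi\le CvL$. Lemma 3 therefore applies with $V=c/(vL)$ on $S^\delta$ and $V=0$ elsewhere, and gives $g_\pi\ge c/L$ on $S^{\sqrt v}$.

For $\alpha=p$, the rate $v$ is the order of the second-order corrections in [4, 21].

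**5. Further extensions.** We now leave the normal model. Let $X_1,\dots,X_n$ be i.i.d. from $P_\theta$, where $\theta$ ranges over an open set $\Theta\subset R^p$. Assume that the Fisher information $J(\theta)$ is continuous and positive definite. We use two standard conditions, each required along every sequence $\theta_n\to\theta\in\Theta$.

(A1) There are statistics $\Delta_n$, converging in law to $N_p(0,J(\theta))$ under $\theta_n$, such that for every $h_n\to h$,

$$\log\frac{dP^n_{\theta_n+h_n/\sqrt n}}{dP^n_{\theta_n}}=h'\Delta_n-\tfrac12h'J(\theta)h+o_P(1).$$

(A2) There is a fixed sequence of estimators $\hat\theta_n$ such that, under $\theta_n$, $\sqrt n(\hat\theta_n-\theta_n)$ converges to $N_p(0,J(\theta)^{-1})$ in law and in second moments.

Condition (A1) holds when the square root of the density is continuously differentiable in $L^2$ ([5], Section 2.1). Conditions under which maximum likelihood and Bayes estimators satisfy (A2) are given in [14].

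For a sequence of estimators $T_n$, put

$$r_n(\theta)=nE_\theta(T_n-\theta)'J(\theta)(T_n-\theta).$$

We call $T_n$ *locally asymptotically minimax* if $\limsup_n\sup_Kr_n\le p$ for every compact $K\subset\Theta$, so that it attains Hájek's bound [12] everywhere. It is *superefficient* at $\theta$ if $\limsup_nr_n(\theta)<p$.

THEOREM 3. *Assume* (A1) *and* (A2)*, and let $E\subset\Theta$. Some locally asymptotically minimax sequence is superefficient at every point of $E$ if and only if $E$ is thin. The necessity uses only* (A1).

PROOF. *Necessity.* Let $K_1\subset K_2\subset\cdots$ be compact sets exhausting $\Theta$. The points of superefficiency are covered by the sets

$$S_k=\{\theta\in K_k:r_n(\theta)\le p-1/k\text{ for all }n\ge k\}.$$

Fix $k$ with $S=S_k$ nonempty. We show that $\dim_{\rm A}S<p-2$.

Take any $\theta_j\in S$ and $\delta_j\to0$, and put

$$F_j=\{(\theta'-\theta_j)/\delta_j:\theta'\in S\cap B(\theta_j,\delta_j)\}.$$

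Along a subsequence, $\theta_j\to\theta\in K_k$, and the closures of $F_j$ converge in the Hausdorff metric to a compact set $F$ containing $0$. Write $J=J(\theta)$. We claim that $J^{1/2}F$ satisfies condition (i) of Theorem 2 with $\gamma=1/k$.

Given $v>0$, let $n_j=\lceil1/(v\delta_j^2)\rceil$ and $\xi_j=\sqrt{n_j}(T_{n_j}-\theta_j)$. Under $\theta_j$, the $\xi_j$ have bounded second moments. Along a further subsequence, therefore, $(\xi_j,\Delta_{n_j})$ converges in law to some $(\xi,\Delta)$.

Let $h_j\to h$. By (A1) and Le Cam's third lemma, the limit law under $\theta_j+h_j/\sqrt{n_j}$ is the law of $(\xi,\Delta)$ tilted by $\exp(h'\Delta-h'Jh/2)$. Under the tilted law $J^{-1}\Delta\sim N_p(h,J^{-1})$, while the conditional law of $\xi$ given $\Delta$ does not depend on $h$. Thus $\xi$ is a randomized estimator of $h$ in a normal model. Fatou's lemma gives

$$E_h(\xi-h)'J(\xi-h)\le\liminf_jr_{n_j}(\theta_j+h_j/\sqrt{n_j}).$$

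The right side is at most $p$ for every $h$. If $h\in v^{-1/2}F$, we can choose the $h_j$ so that $\theta_j+h_j/\sqrt{n_j}\in S$, and the right side is then at most $p-1/k$. Replacing $\xi$ by $E[\xi|\Delta]$ and setting $\mu=\sqrt vJ^{1/2}h$ proves the claim.

The eigenvalues of $J(\cdot)$ are bounded above and below on $K_k$. By (11), every such limit set $F$ is covered by $C\eta^{-(p-2-\varepsilon)}$ balls of radius $\eta$, for all $\eta\le1$. Here $C$ and $\varepsilon\in(0,1)$ do not depend on $F$. For $p\le2$ this is impossible, so $S$ must be empty.

For $p\ge3$, put $s=p-2-\varepsilon/2$. Fix $\eta<1$ so small that every $F$ is covered by at most $\eta^{-s}$ balls of radius $\eta/4$. Then there is a $\delta_0>0$ with the following property: for all $\theta\in S$ and $\delta\le\delta_0$, the set $S\cap B(\theta,\delta)$ is covered by at most $\eta^{-s}$ balls of radius $\eta\delta$ centered in $S$. Indeed, a sequence of counterexamples would have a subsequence with $F_j$ eventually within distance $\eta/4$ of a limit set $F$. The covering of $F$ would then supply the required covering of $F_j$.

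Iterating $m$ times covers $S\cap B(\theta,\delta)$ by $\eta^{-sm}$ balls of radius $\eta^m\delta$. Since $S$ is bounded, $\dim_{\rm A}S\le s<p-2$.

*Sufficiency.* If $E$ is empty, take $T_n=\hat\theta_n$. Otherwise, write $E=\bigcup_{k\ge1}E_k$ with each $E_k$ nonempty and $\dim_{\rm A}E_k<p-2$. For a positive definite matrix $H$, let $\pi_{k,H}$ be the prior (8) for the set $H^{1/2}E_k$, with an exponent $b$ depending only on $k$. Define

$$u_{n,H}(x)=n^{-1/2}\sum_k2^{-k}\,\nabla\log m_{\pi_{k,H}}(x;1/n).$$

In the normal problem with $v=1/n$, the estimator $x+n^{-1/2}u_{n,H}(x)$ is a convex combination of minimax Bayes rules. It is therefore minimax, and its gain on $H^{1/2}E_k$ is at least some $c_k(H)>0$ that does not depend on $n$. By the last sentence of the proof of Theorem 2, $c_k(H)$ is bounded below on compact sets of positive definite matrices. By Lemma 3, each function $z\mapsto u_{n,H}(x+z/\sqrt n)$ is bounded by $\sqrt p$ and has Lipschitz constant at most $p$.

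Apply the estimator of (A2) to the first $\lfloor\sqrt n\rfloor$ observations, and round the result to the grid $n^{-1}\mathbb Z^p$ to obtain $\tilde\theta$. Put $H=J(\tilde\theta)$ if $\tilde\theta\in\Theta$ and $J(\tilde\theta)\ge I/\log n$, and put $H=I$ otherwise. Let $\hat\theta$ be the estimator of (A2) computed from the remaining observations, and set

$$T_n=\hat\theta+n^{-1/2}H^{-1/2}u_{n,H}(H^{1/2}\hat\theta).$$

Let $\theta_n\to\theta\in\Theta$. By Chebyshev's inequality, the event $\|\tilde\theta-\theta_n\|>n^{-1/8}$ has probability $O(n^{-1/4})$. This event is independent of $\hat\theta$, and $n\|T_n-\hat\theta\|^2\le p\log n$. It therefore contributes $o(1)$ to $r_n(\theta_n)$.

Off this event, $H\to J(\theta)$ uniformly. Condition on $\tilde\theta$, and write

$$\sqrt nH^{1/2}(T_n-\theta_n)=\zeta+\beta(\zeta),$$

where

$$\zeta=\sqrt nH^{1/2}(\hat\theta-\theta_n),\qquad\beta(z)=u_{n,H}(H^{1/2}\theta_n+z/\sqrt n).$$

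By (A2), $\zeta$ can be coupled with $Z\sim N_p(0,I)$ so that $E\|\zeta-Z\|^2\to0$, uniformly over these values of $\tilde\theta$. The bounds on $\beta$ then show that the conditional risk is $E\|Z+\beta(Z)\|^2+o(1)$.

This expectation equals $p$ minus the gain at $H^{1/2}\theta_n$ in the normal problem. Hence $\limsup_nr_n(\theta_n)\le p$ along every convergent sequence, which is local asymptotic minimaxity. Taking $\theta_n\equiv\theta\in E_k$ gives $\limsup_nr_n(\theta)<p$. □

For locally asymptotically minimax estimators, Theorem 3 sharpens Le Cam's theorem by two dimensions. When $p\ge3$, their points of superefficiency have $(p-2)$-dimensional Hausdorff measure zero. They can nevertheless form a set of Hausdorff dimension exactly $p-2$, as a union of self-similar sets with dimensions increasing to $p-2$ shows. A smooth submodel can consist of points of superefficiency if and only if its codimension is at least three.

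We have not determined the best power of the logarithm in Theorem 1(ii), or the best constant in (7) for a given set. Our priors are improper, and it remains to find out how much of (7) can be retained, at a fixed noise level, by proper priors of the kind constructed in [3].
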